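\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bbf}{\mathbf B}
\newcommand{\Cbf}{\mathbf C}
\newcommand{\Sbf}{\mathbf S}
\newcommand{\pbf}{\mathbf p}
\newcommand{\nbf}{\mathbf n}
\newcommand{\hbf}{\mathbf h}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Irm}{\mathrm I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
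\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Top-dimensional singularities in generic metrics]{Top-dimensional singularities of area-minimizing integral currents in generic metrics of high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study area-minimizing integral currents of dimension $m\geq 3$ in a manifold with a $C^k$-generic metric. Fix a number $\Lambda$ and suppose that the codimension is large in terms of $m$, $k$ and $\Lambda$. We prove that the non-flat singular points of density at most $\Lambda$ form an $\Hcal^{m-2}$-null set. We prove the same for the flat singular points of density and singularity degree at most $\Lambda$, provided that their fine blow-ups have no repeated sheet, or that no further branching accumulates at them nontangentially. The results hold simultaneously for all local minimizers.
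\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed smooth manifold of dimension $n$ with a Riemannian metric $g$. Let $T$ be an $m$-dimensional integral current which minimizes area in an open set $\Omega\subset\Sigma$: its mass cannot be lowered by adding the boundary of an integral current supported in $\Omega$. We write $\Sing(T)$ for the set of points of $\Omega\cap\spt(T)\setminus\spt(\partial T)$ near which $T$ is not an integer multiple of an embedded submanifold.

Almgren \cite{Alm} proved that $\Sing(T)$ has dimension at most $m-2$. De Lellis, Minter and Skorobogatova \cite{DLSk1,DLSk2,DMS} proved that it is $(m-2)$-rectifiable, and in Euclidean space this is also a result of the independent program of Krummel and Wickramasekera, see \cite{KW}. These works divide the singular set into
\begin{itemize}
\item the set $\mathfrak F(T)$ of \emph{flat} singular points, where some tangent cone is a plane with multiplicity $Q\geq 2$;
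\item the set of \emph{non-flat} singular points, at $\Hcal^{m-2}$-a.e.\ of which the tangent cone is a sum of planes crossing along an $(m-2)$-dimensional spine.
\end{itemize}
At a flat point $x$ the separation of the sheets is described by homogeneous $Q$-valued functions, the \emph{fine blow-ups}. Their common degree is the \emph{singularity degree} $\Irm(T,x)$.

The standard examples with $\Hcal^{m-2}(\Sing(T))>0$ are holomorphic, or live in metrics designed for the purpose \cite{Liu1}. It is natural to ask whether the $(m-2)$-dimensional part of the singular set is present at all in a typical metric. We prove the following result in this direction.

\begin{theorem}\label{t:main}
For all integers $m\geq 3$, $k\geq 4$ and $\Lambda\geq 2$ there is $n_0=n_0(m,k,\Lambda)$ with the following property. If $\dim\Sigma\geq n_0$, there is a residual set of $C^k$ metrics on $\Sigma$ for which every $m$-dimensional area-minimizing integral current $T$, in every open subset of $\Sigma$, satisfies
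\begin{itemize}
\item[(i)] $\Hcal^{m-2}\big(\{x\in\Sing(T)\setminus\mathfrak F(T):\Theta(T,x)\leq\Lambda\}\big)=0$;
\item[(ii)] $\Hcal^{m-2}\big(\{x\in\mathfrak F(T):\Theta(T,x)\leq\Lambda,\ \Irm(T,x)\leq\Lambda,\ x\text{ is tame}\}\big)=0$.
\end{itemize}
\end{theorem}

A flat point is \emph{tame} if its fine blow-ups have no repeated sheet, or if the current is unbranched in a nontangential neighborhood of the point, see Definition \ref{d:tame}. The first condition always holds for $Q=2$. It also holds at $\Hcal^{m-2}$-a.e.\ point where the singularity degree has denominator $Q$ or $Q-1$. The second condition allows any number of Puiseux exponents, and it is what one sees at a general point of the singular set of a complex variety. In (i) the planes of the tangent cone may have any multiplicities compatible with the density bound.

Theorem \ref{t:main} falls short of the statement which we expect to be true, namely that $\Hcal^{m-2}(\Sing(T))=0$ for $C^\infty$-generic metrics in every codimension. We need $k<\infty$ and large codimension, and we do not treat flat points which are not tame.

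The reason for the theorem is that a singular set of codimension two is overdetermined. Near it the current carries harmonic functions which are not Lipschitz, such as a constant on each plane or a root of the complex coordinate. The restriction of a smooth ambient function cannot contain these modes, at any point of the singular set. On the other hand, a rough perturbation of the metric creates them.

The difficulty is that $\Sing(T)$ might be a Cantor set of positive measure. Very little is known about $T$ in its gaps, and the effect of the gaps can be much larger than that of a $C^k$-small perturbation. We use the codimension to avoid estimating this effect. A dimension count shows that, up to errors of very high order, it takes values in a subspace whose dimension does not depend on $n$. In the remaining directions the coordinates solve a scalar Poisson equation on $T$, with a right-hand side given by the perturbation. We choose for the latter a lacunary series, and after a blow-up we reach an overdetermined linear problem with no solution.

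\subsection{Comparison with earlier work}
White \cite{Whi} proved that two-dimensional homologically area-minimizing currents are smooth for generic metrics. His proof starts from the description of such currents as branched immersions, which has no counterpart for $m\geq3$. For hypersurfaces generic smoothness is known up to ambient dimension $11$, see \cite{CMSW}, by arguments based on the maximum principle. In higher dimension and codimension generic smoothness is false: Liu \cite{Liu2} found open sets of metrics for which the singular set has dimension at least $\max\{m-5,m-c\}$, where $c\geq3$ is the codimension; see also \cite{Liu3}. These lower bounds do not exceed $m-3$. We know of no result in the literature which removes $(m-2)$-dimensional singular sets of integral currents generically when $m\geq3$.

Several of our tools have a history. The dimension count is a version with a source term of the bound of Colding and Minicozzi \cite{CM} and Li \cite{Li} for harmonic functions of polynomial growth. Colding and Minicozzi used that bound to confine minimal submanifolds to affine subspaces. The use of Baire's theorem to obtain local non-solvability goes back to Lewy \cite{Lew}. Section \ref{s:spine} combines Wiener's criterion with an averaging argument of Marcinkiewicz type. Section \ref{s:holder} uses a three-annulus argument in the manner of Simon \cite{Sim}. Exact minimal graphs, improved by iteration, replace the center manifold in the work of Brena, De Lellis and Franceschini \cite{BDF}, and we use them similarly in Section \ref{s:center}.

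\section{Preliminaries and main results}\label{s:prelim}

In this section we recall the structure theory, define the residual set of metrics and divide Theorem \ref{t:main} into two statements. We fix $m$, $k$ and $\Lambda$. For points of $\Sing(T)$, ``a.e.'' always refers to $\Hcal^{m-2}$.

\subsection{Tangent cones and fine blow-ups}
By Nash's theorem \cite{Nash} we regard $(\Sigma,g)$ as a $C^k$ submanifold of a Euclidean space, so that \cite{DLSk1,DLSk2,DMS} apply. We write $T_{x,r}$ for the image of $T$ under $p\mapsto(p-x)/r$. The symbol $\Bbf_r$ denotes balls and tubular neighborhoods, in the Euclidean space or in a chart, and $B_r$ denotes $m$-dimensional disks. The orthogonal projection onto a plane $\pi$ is $\pbf_\pi$.

\begin{theorem}[\cite{DLSk1,DLSk2,DMS}]\label{t:known}
The set $\Sing(T)$ is $(m-2)$-rectifiable. Moreover:
\begin{itemize}
\item[(i)] At a.e.\ non-flat singular point the tangent cone is unique and equals $\sum_{l=1}^NQ_l\llbracket\pi_l\rrbracket$, where $N\geq2$ and any two of the planes $\pi_l$ intersect exactly in the same $(m-2)$-plane $L$.
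\item[(ii)] At a.e.\ $x\in\mathfrak F(T)$ we have $\Irm(T,x)>1$. At every such point the tangent cone is a unique plane $Q\llbracket\pi\rrbracket$, and for every $\gamma<\min\{\Irm(T,x)-1,\frac12\}$
\[
r^{-m}\int_{\Bbf_r(x)}|\vec T-\vec\pi|^2\,d\|T\|=O(r^{2\gamma})\,.
\]
\end{itemize}
\end{theorem}

The next statement summarizes the construction of fine blow-ups in \cite[Sections 6 and 7]{DS3} and \cite[Section 2]{DLSk1}. Their homogeneity is one of the main results of \cite{DLSk1}.

\begin{theorem}\label{t:fine}
Let $x\in\mathfrak F(T)$ with $\Irm(T,x)>1$ and tangent cone $Q\llbracket\pi\rrbracket$. Every sequence $r_i\downarrow0$ has a subsequence for which there are surfaces $\Mcal_i\subset(\Sigma-x)/r_i$ converging to $\pi$ in $C^3(\Bbf_4)$, Lipschitz $Q$-valued normal sections $N_i$ over $\Mcal_i$, and positive numbers $\hbf_i\to0$ such that:
\begin{itemize}
\item[(i)] $\mathrm{Lip}(N_i)\to0$, and in $\Bbf_3$ the current $T_{x,r_i}$ differs from the graph of $N_i$ by a current of mass $o(\hbf_i^2)$;
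\item[(ii)] $N_i/\hbf_i$ converges strongly in $W^{1,2}(B_3)$ to a nonzero Dir-minimizer $\varphi$ with average zero, which is homogeneous of degree $\Irm(T,x)$.
\end{itemize}
\end{theorem}

The maps $\varphi$ are the fine blow-ups at $x$. We write $\pbf_i$ for the nearest point projection onto $\Mcal_i$ and set $\nbf_i(p):=p-\pbf_i(p)$.

\begin{definition}\label{d:tame}
A point $x$ as in Theorem \ref{t:fine} is \emph{tame} if at least one of the following holds.
\begin{itemize}
\item[(a)] Every fine blow-up at $x$ takes $Q$ distinct values almost everywhere.
\item[(b)] There is an $(m-2)$-plane $L\subset\pi$ such that, for every $\delta>0$ and all sufficiently small $r$, the set $\spt(T_{x,r})\cap\Bbf_1\setminus\Bbf_\delta(L)$ consists of regular points at which $\pbf_\pi$ restricts to a local diffeomorphism.
\end{itemize}
\end{definition}

We will often use the following fact. If $E$ is an arbitrary subset of a $C^1$ submanifold $S$ of dimension $m-2$, then a.e.\ $x\in E$ has outer density one in $S$. We call such an $x$ a \emph{density point} of $E$. For every $r_i\downarrow0$, each point of $T_xS$ is then a limit of points of $(E-x)/r_i$. Up to a null set, $\Sing(T)$ is covered by countably many such $S$.

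\subsection{The generic metrics}
Fix finitely many charts of $\Sigma$, defined on $\Bbf_2\subset\R^n$, such that the images of $\Bbf_{1/2}$ cover $\Sigma$. For a finite set $\Xi\subset\mathbb Q^n$ and $R=2^{-J}$, define in each chart
\[
\phi_{R,\Xi}(x):=R^{2k+\Lambda}\sum_{j=0}^J2^{-5j/2}\sum_{\theta\in\Xi}\cos(2^j\theta\cdot x/R)\,.
\]
Given a chart, a set $\Xi$ and an integer $D\geq1$, consider the $C^k$ metrics $g$ for which there are a dyadic $R<1/D$ and a smooth metric $g_0$ with
\begin{equation}\label{e:generic}
\|g_0\|_{C^D(\Bbf_1)}<\log(1/R)\,,\qquad\|g-e^{2\phi_{R,\Xi}}g_0\|_{C^1(\Bbf_1)}<R^D\,.
\end{equation}
This set is open. It is dense because $\phi_{R,\Xi}\to0$ in $C^k$ as $R\to0$: a smooth $g_0$ is the limit of the metrics $e^{2\zeta\phi_{R,\Xi}}g_0$, where $\zeta$ is a cut-off equal to $1$ on $\Bbf_1$. We let $\mathcal G$ be the intersection of these countably many sets. It is residual.

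\subsection{Subdivision}
Theorem \ref{t:main} is the combination of the following two statements, where $n_0$ depends only on $m$, $k$ and $\Lambda$.

\begin{theorem}\label{t:nonflat}
If $n\geq n_0$ and $g\in\mathcal G$, the non-flat singular points of density at most $\Lambda$ form an $\Hcal^{m-2}$-null set.
\end{theorem}

\begin{theorem}\label{t:flat}
If $n\geq n_0$ and $g\in\mathcal G$, the tame points of density and singularity degree at most $\Lambda$ form an $\Hcal^{m-2}$-null set.
\end{theorem}

In both cases we argue by contradiction at a typical point $x_0$ of the set in question, with the following normalization. Set
\[
\alpha:=\frac1{2m\Lambda}\,,\qquad\eps:=\frac{\alpha}{20(m+\Lambda+4)}\,,\qquad A:=2k+2\Lambda+1\,.
\]

\begin{assumption}\label{a:main}
We have $g\in\mathcal G$, $x_0\in\Sing(T)$ and $\Theta(T,x_0)\leq\Lambda$. We compose a chart with an affine map so that $x_0=0$ and $g(0)$ is the Euclidean metric $g_{\rm e}$. We fix $\Xi$, let $R\to0$ along the sequence given by \eqref{e:generic} for $D\to\infty$, and dilate by $1/R$, keeping the names $T$, $g$ and $g_0$. With
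\[
\tau:=R^\alpha\,,\qquad a:=R^{2k+\Lambda}\,,
\]
we then have on $\Bbf_2$, for every $D$ and all small $R$ in the sequence,
\begin{gather}
\|g-e^{2\phi}g_0\|_{C^1}\leq R^D\,,\qquad\|g_0-g_{\rm e}\|_{C^D}\leq\tau\,,\qquad\|\phi\|_{C^{2,1/2}}\leq Ca\,,\label{e:metric}\\
\phi(x)=a\sum_{j=0}^J2^{-5j/2}\sum_{\theta\in\Xi}\cos(2^j\theta\cdot x+\omega_{j,\theta})\,.\label{e:phi}
\end{gather}
Here the $\omega_{j,\theta}$ are phases, and $\Xi$ now denotes the frequencies in the new coordinates.
\end{assumption}

The point $x_0$ will come with an $(m-2)$-plane $L$, and we choose $\Xi$ so that
\begin{itemize}
\item[($\Xi$1)] no nonzero polynomial of degree at most $\Lambda+2$ vanishes on $\Xi$;
\item[($\Xi$2)] the numbers $|\pbf_L\theta|$, $\theta\in\Xi$, are distinct and lie in $]1,2[$;
\item[($\Xi$3)] if $x_0$ is flat with tangent plane $\pi\supset L$, then $0<|\pbf_\pi\theta-\pbf_L\theta|<1$ for all $\theta\in\Xi$.
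\end{itemize}
These conditions define a nonempty open set of tuples of sufficiently many vectors. They can therefore be met by frequencies which are rational in the original chart.

\emph{Constants $C,c$ are independent of $R$, but may depend on $n$, $g$, $T$, $x_0$ and $\Xi$. In contrast, all bounds on the dimension of subspaces depend only on $m$, $k$ and $\Lambda$}, and we call such dimensions \emph{bounded}. Radii written as powers of $R$ are rounded to powers of $2$.

\part{Linear theory}

\section{The Poisson equation on the current}\label{s:poisson}

Let $\mu:=\|T\|$. We write $\nabla u$ for the tangential gradient of an ambient function $u$, and $\Delta u$ for the trace of its $g$-Hessian on the tangent plane of $T$. Stationarity gives $\int\nabla u\cdot\nabla\zeta\,d\mu=-\int\zeta\Delta u\,d\mu$ for compactly supported $\zeta$. This identity also defines weak solutions in the $W^{1,2}(\mu)$-closure of the $C^1$ functions. Suprema are essential suprema with respect to $\mu$. We set
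\[
|u|_{x,r}^2:=r^{-m}\int_{\Bbf_r(x)}u^2\,d\mu\,,\qquad
\|F\|_{x,r}:=\sup_{y,\ 0<s\leq r}\Big(\frac rs\Big)^{3/4}s^{2-m}\int_{\Bbf_s(y)\cap\Bbf_r(x)}|F|\,d\mu\,,
\]
and omit $x$ when it is the origin. Note that $\|F\|_{x,r}\leq Cr^2\sup|F|$, and that $\|F\|_{x',s}\leq(s/r)^{3/4}\|F\|_{x,r}$ when $\Bbf_s(x')\subset\Bbf_r(x)$. For a vector-valued function $z$ we write $z^\nu:=\nu\cdot z$. Assumption \ref{a:main} is in force throughout this section.

\begin{lemma}\label{l:basic}
Let $x\in\Bbf_1$ and $r\leq1$.
\begin{itemize}
\item[(i)] If $\Delta u=F$ in $\Bbf_r(x)$, then $\sup_{\Bbf_{r/2}(x)}|u|\leq C_0|u|_{x,r}+C\|F\|_{x,r}$, where $C_0$ depends only on $m$. Moreover $\|\nabla u\|_{x,r/2}\leq C(\sup_{\Bbf_r(x)}|u|+\|F\|_{x,r})$.
\item[(ii)] For bounded $F$ there is a solution $v$ of $\Delta v=F$ in $\Bbf_r(x)$, linear in $F$, with $\sup|v|\leq C\|F\|_{x,r}$.
\item[(iii)] Let $w$ be a $C^2$ vector-valued function with $|\Delta w|\leq|w|+|\nabla w|+\eta$ in $\Bbf_r(x)$, where $\eta$ is a constant. Then
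\[
\sup_{\Bbf_{r/2}(x)}|w|+\Big(r^{2-m}\int_{\Bbf_{r/2}(x)}|\nabla w|^2d\mu\Big)^{1/2}\leq Cr^{-m}\int_{\Bbf_r(x)}|w|\,d\mu+C\eta\,.
\]
\end{itemize}
\end{lemma}

The next lemma is the dimension count.

\begin{lemma}\label{l:rank}
For every $B>0$ there is $d=d(m,\Lambda,B)$ with the following property. Let $r_2<r_1\leq1$ be dyadic. Let $\nu\mapsto u^\nu$ be a linear map from a Euclidean space of dimension $d$ to functions on $\Bbf_{r_1}$ with bounded Laplacian. Suppose that, for some function $b\geq0$ and all unit vectors $\nu$,
\[
|u^\nu|_{r_1}\leq1\,,\qquad\|\Delta u^\nu\|_r\leq b(r)\quad\text{for all dyadic }r\in[r_2,r_1]\,.
\]
Then there is a unit vector $\nu$ such that either $|u^\nu|_r\leq Cb(r)$ for some dyadic $r\in\,]r_2,r_1]$, or $|u^\nu|_{r_2}\leq(r_2/r_1)^B$.
\end{lemma}

We use it in two ways. First, take $b=0$ and apply the min-max principle: a linear family of harmonic functions, of any dimension, satisfies the second alternative on a whole subspace of codimension less than $d$. Second, take $B=1+A/\eps$ and apply Lemma \ref{l:basic}(i) to get the following.

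\begin{corollary}\label{c:scale}
Let $r_1=R^{2\eps}$, $r_2=R^{3\eps}$ and $b\geq R^A$. There is a bounded $d$ such that every family as in Lemma \ref{l:rank} contains a function $u^\nu$, $|\nu|=1$, with $\sup_{\Bbf_{r/2}}|u^\nu|\leq Cb(r)$ for some dyadic $r\in[r_2,r_1]$.
\end{corollary}

The main result of this section says that smooth lower order terms act only in a bounded number of directions.

\begin{proposition}\label{p:decouple}
Let $\rho\in\,]0,1]$ be independent of $R$, and let $z:\Bbf_\rho\to\R^n$ be of class $C^2$ with $|z(0)|\leq C\tau$ and $|Dz|\leq C$. Suppose that $\Delta z=\Gamma(z)[\Pi]+F$, where:
\begin{itemize}
\item[(a)] $\Gamma$ is a function on a fixed neighborhood of $0$, whose values are linear maps from symmetric matrices to $\R^n$, and $\|\Gamma\|_{C^D}\leq C_D\tau$ for every $D$;
\item[(b)] $\Pi$ is a field of symmetric matrices with $|\Pi\nu|\leq C|\nabla z^\nu|$ for all $\nu\in\R^n$;
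\item[(c)] $\|F^\nu\|_\rho\leq\eta$ for all unit $\nu\perp W_0$, where $\dim W_0\leq m$ and $R^A\leq\eta\leq1$.
\end{itemize}
Then there is a subspace $W\supset W_0$ of bounded dimension such that, for $r_1=R^{2\eps}$ and all unit $\nu\perp W$,
\[
\sup_{\Bbf_{r_1}}|z^\nu|+\|\nabla z^\nu\|_{r_1}\leq C\eta\,,\qquad\|\Delta z^\nu-F^\nu\|_{r_1}\leq C\tau\eta\,.
\]
\end{proposition}

\subsection{Proof of Lemma \ref{l:basic}}
Fix a smooth nonincreasing function $\psi$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty[$, and let $\Psi(t):=\int_t^\infty s\psi(s)\,ds$. Let $d_y$ be the geodesic distance from $y\in\spt(T)$, and for a function $v$ set $M(\rho):=\rho^{-m}\int v\,\psi(d_y/\rho)\,d\mu$. Testing stationarity with $v\,\psi(d_y/\rho)$ times the ambient gradient of $d_y^2/2$ gives
\begin{equation}\label{e:mean}
\begin{split}
\rho M'(\rho)={}&-\rho^{2-m}\int\nabla v\cdot\nabla[\Psi(d_y/\rho)]\,d\mu
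-\rho^{-m}\int v\,\tfrac{d_y}\rho\,\psi'\big(\tfrac{d_y}\rho\big)(1-|\nabla d_y|^2)\,d\mu\\
&+O\Big(\rho^{2-m}\int|v|\,\psi(d_y/\rho)\,d\mu\Big)\,.
\end{split}
\end{equation}
The constant in the last term is controlled by the curvature of $g$, and tends to $0$ with $R$. If $v\geq0$ and $\Delta v\geq-|F|$, the first term is at least $-\rho^{2-m}\int_{\{d_y<\rho\}}|F|\,d\mu$ and the second is nonnegative. Integrating in $\rho$, and using that the density is at least $1$, we find for $\mu$-a.e.\ $y$
\begin{equation}\label{e:mvi}
v(y)\leq C(m)\,s^{-m}\int_{\Bbf_s(y)}v\,d\mu+C\|F\|_{y,s}\,.
\end{equation}
For $v=|u|$ this gives the first estimate of (i) with the $L^1$ norm. Once (ii) is known, we may subtract the solution given there and apply \eqref{e:mvi} to the square of the remaining harmonic function. This gives the stated form, with $C_0=C_0(m)$. The second estimate of (i) follows from H\"older's inequality and from Caccioppoli's inequality
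\begin{equation}\label{e:cacc}
\int\zeta^2|\nabla u|^2d\mu\leq4\int u^2|\nabla\zeta|^2d\mu+2\int\zeta^2|uF|\,d\mu\,.
\end{equation}

For (ii), the inequality $\Delta d_x^2\geq m$ gives a Poincar\'e inequality for functions with zero boundary values, so the Dirichlet problem has a solution $v$. Extended by zero, it satisfies $\Delta|v|\geq-|F|\mathbf 1_{\Bbf_r(x)}$. Testing with $4r^2-d_x^2$ yields $\int|v|\,d\mu\leq Cr^m\|F\|_{x,r}$, and we conclude by \eqref{e:mvi}.

In (iii), the function $v=|w|^2+\eta^2$ satisfies $\Delta v\geq|\nabla w|^2-Cv$. Thus \eqref{e:mean} bounds $\sup v$ by the average of $v$ on a larger ball, and testing with a cut-off bounds the energy in the same way. The usual interpolation argument replaces the $L^2$ norm of $w$ by its $L^1$ norm. \qed

\subsection{Proof of Lemma \ref{l:rank}}
Let $v_1,\dots,v_d$ be harmonic in $\Bbf_r$ and satisfy $|\sum c_iv_i|_r\leq2|c|$ for all $c\in\R^d$. Lemma \ref{l:basic}(i), applied to all these combinations, gives $\sum v_i^2\leq4C_0^2$ in $\Bbf_{r/2}$. The mass ratios at the origin are at most $2\Lambda$, so $\sum|v_i|_{r/2}^2\leq C_1(m,\Lambda)$.

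Suppose that the first alternative fails at a radius $r$, with a large constant $C$. Let $u_1,\dots,u_d$ be a basis of the family which is orthonormal for $|\cdot|_r$. By Lemma \ref{l:basic}(ii) we can write $u_i=v_i+e_i$, where the $v_i$ are harmonic and $|\sum c_ie_i|_r\leq d^{-1/2}|c|$. Therefore
\[
\sum_i|u_i|_{r/2}^2\leq2C_1+2^{m+1}=:C_2(m,\Lambda)\,.
\]
By the arithmetic-geometric mean inequality, passing from $|\cdot|_r$ to $|\cdot|_{r/2}$ multiplies the Gram determinant of the family by at most $(C_2/d)^d$. Choose $d\geq4^BC_2$. If the first alternative fails at every radius, the Gram determinant at $r_2$ is at most $(r_2/r_1)^{2Bd}$. The least eigenvalue of the Gram matrix is then at most $(r_2/r_1)^{2B}$. \qed

\subsection{Proof of Proposition \ref{p:decouple}}
On $\Bbf_{R^\eps}$ we have $|z|\leq CR^\eps$. At the cost of an error $C\tau R^A\leq C\tau\eta$, we may thus replace $\Gamma$ by its Taylor polynomial of degree $\lceil A/\eps\rceil$. For a subspace $W$, let $W'$ be the span of $W$ and of all vectors $\Gamma(\xi)[B]$ with $\xi\in W$ and $B\in W\otimes W$ symmetric. Since $\Gamma$ is a polynomial of bounded degree, $\dim W'$ is bounded if $\dim W$ is.

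Let $l_*:=\lceil A/\alpha\rceil$ and $\rho_l:=R^{\eps+l\eps/(l_*+1)}$. For $l\leq l_*$ we construct subspaces $W_l\supset W_0$ of bounded dimension with
\begin{equation}\label{e:ind}
\sup_{\Bbf_{\rho_l}}|z^\nu|+\|\Delta z^\nu\|_{\rho_l}\leq C(\eta+\tau^l)\qquad\text{for all unit }\nu\perp W_l\,.
\end{equation}
This is clear for $l=0$. Assume it for $l$. By Lemma \ref{l:basic}(i) the same bound holds for $\|\nabla z^\nu\|_{\rho_l/2}$. Let $\pbf$ be the projection onto $W_l$. If $\nu\perp W_l'$ is a unit vector, then $\nu\cdot\Gamma(\pbf z)[\pbf\Pi\pbf]=0$, and (a) and (b) give
\[
|\nu\cdot\Gamma(z)[\Pi]|\leq C\tau\big(|\pbf^\perp z|+|\nabla\pbf^\perp z|\big)\,.
\]
Consequently
\begin{equation}\label{e:ind2}
\|\Delta z^\nu-F^\nu\|_{\rho_l/2}\leq C\tau(\eta+\tau^l)\qquad\text{for all unit }\nu\perp W_l'\,.
\end{equation}
By Lemma \ref{l:basic}(ii), on $\Bbf_{\rho_l/2}$ these $z^\nu$ differ by at most $C(\eta+\tau^{l+1})$ from a bounded linear family of harmonic functions. By the remark after Lemma \ref{l:rank} and by Lemma \ref{l:basic}(i), the latter are at most $CR^A$ on $\Bbf_{\rho_{l+1}}$, for all unit $\nu$ in a subspace of bounded codimension. We let $W_{l+1}\supset W_l'$ be the orthogonal complement of this subspace, and \eqref{e:ind} follows for $l+1$.

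Since $\tau^{l_*}\leq\eta$, the estimates \eqref{e:ind} and \eqref{e:ind2} prove the proposition with $W=W_{l_*}'$. \qed

\section{An overdetermined problem}\label{s:bessel}

Our blow-ups will lead to the operator
\[
\mathcal L_\kappa:=\partial_s^2+s^{-1}\partial_s-\kappa^2s^{-2}+\Delta_y\,,\qquad(y,s)\in L\times\,]0,\infty[\,,
\]
which is the Laplacian on the angular mode $e^{i\kappa\vartheta}$ around $L$. We write $J_p$ and $K_\kappa=K_{-\kappa}$ for the usual Bessel functions. For $p+1>|\kappa|$ and $b_0,b>0$ we have, by \cite[\S13.45]{Wat},
\begin{equation}\label{e:watson}
\int_0^\infty K_\kappa(b_0s)J_p(bs)\,s^{\kappa+p+1}ds=\frac{(2b_0)^\kappa(2b)^p\,\Gamma(\kappa+p+1)}{(b_0^2+b^2)^{\kappa+p+1}}\,.
\end{equation}
For $p=0$ this also holds with $b=0$.

\begin{lemma}\label{l:bessel}
Let $|\kappa|\leq\frac12<\sigma$ and assume {\rm($\Xi$2)}. Let
\[
f(y,s)=\sum_{j\in\Z}\sum_{\theta\in\Xi}\Big(f^+_{j,\theta}(s)e^{i2^j\theta\cdot y}+f^-_{j,\theta}(s)e^{-i2^j\theta\cdot y}+p_{j,\theta}(y,s)\Big)\,,
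\]
where the $p_{j,\theta}$ are affine in $y$, and the series converges pointwise with partial sums bounded by a fixed polynomial. Suppose that $\mathcal L_\kappa V=f$ and $|V|\leq Cs^\sigma$ on $\{|y|<\rho,\ 0<s<\rho\}$ for some $\rho>0$. Then for every $\theta\in\Xi$ and every $D$
\[
\int_0^\infty f^+_{j,\theta}(s)\,K_\kappa(2^j|\pbf_L\theta|s)\,s\,ds=O(2^{-jD})\qquad\text{as }j\to+\infty\,.
\]
\end{lemma}

\begin{proof}
Let $\xi:=2^j\pbf_L\theta$, fix $\gamma\in C_c^\infty(L)$ with $\gamma(0)=1$, and for large $j$ set
\[
G(y,s):=\int_L\gamma\big(|\xi|^{-1/2}(\xi'-\xi)\big)\,e^{-i\xi'\cdot y}K_\kappa(|\xi'|s)\,d\xi'\,.
\]
Then $\mathcal L_\kappa G=0$. Since $|\kappa|\leq\frac12$, we have $|(t\partial_t)^lK_\kappa(t)|\leq C_lt^{-1/2}e^{-t/2}$. Integration by parts in $\xi'$ therefore gives, for every $D$,
\[
|G|+|\nabla_yG|+s|\partial_sG|\leq C_D|\xi|^m\,s^{-1/2}e^{-|\xi|s/4}(1+|\xi|^{1/2}|y|)^{-D}\,.
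\]
Let $\zeta=\zeta_1(y)\zeta_2(s)$ be a cut-off which equals $1$ near $(0,0)$ and is supported in $\{|y|<\rho,\ s<\rho\}$. The operator $\mathcal L_\kappa$ is symmetric for the measure $s\,ds\,dy$. A further cut-off at $s\sim t$ produces an error $O(t^{\sigma-1/2})$, which vanishes as $t\downarrow0$. Hence $\int f\zeta G=\int V\mathcal L_\kappa(\zeta G)$.

The functions $\mathcal L_\kappa(\zeta G)$ and $(1-\zeta)G$ vanish near $(0,0)$. So $\int fG\,s\,ds\,dy=O(|\xi|^{-D})$ for every $D$. We now integrate the series term by term, first in $y$. By ($\Xi$2), all frequencies in the series other than $\xi$ are at distance at least $c|\xi|$ from $\xi$. They do not contribute for large $j$, and neither do the affine terms. What remains is $(2\pi)^{m-2}$ times the integral in the statement.
\end{proof}

\part{Non-flat points}

\section{Continuity across the spine}\label{s:spine}

A limit of continuous functions on the rescaled currents could take different values on the different planes of the tangent cone. We show that this does not happen for solutions of the Poisson equation. The results of this section hold for every $C^k$ metric.

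\begin{proposition}\label{p:spine}
For a.e.\ non-flat singular point $x_0$, with tangent cone as in Theorem \ref{t:known}(i), the following holds. Let $r_i\downarrow0$, and let $u_i$ be $C^2$ functions which satisfy, with respect to $T_{x_0,r_i}$ and for some continuous $F$,
\[
\sup_{\Bbf_{1/2}}|u_i|+\|\Delta u_i\|_{1/2}\leq C\,,\qquad\|\Delta u_i-F\|_{1/2}\to0\,.
\]
Then there are functions $U_l\in C^1(\pi_l\cap\Bbf_{1/4})$ with $\Delta_{\pi_l}U_l=F$ which all agree on $L$.
\end{proposition}

We need the following consequence of the excess decay theorem of \cite{DMS}.

\begin{lemma}\label{l:decay}
For a.e.\ non-flat singular point $x$ there is $\beta>0$ such that, for all small $r$,
\[
\spt(T)\cap\Bbf_r(x)\subset\Bbf_{r^{1+\beta}}(\Sbf_{x,r})\,.
\]
Here $\Sbf_{x,r}$ is a union of at most $\Theta(T,x)$ planes through $x$, and as $r\downarrow0$ the direction of each of them is within $o(1)$ of one of the planes $\pi_l$.
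\end{lemma}

\subsection{Proof of Lemma \ref{l:decay}}
Let $Q=\Theta(T,x)$. We may assume that $x$ is a density point of $\{\Theta=Q\}$ in a $C^1$ submanifold $S$. Then $T_xS=L$, by upper semicontinuity of the density. Let $\mathscr C$ be the class of unions $\Sbf$ of at most $Q$ planes of $T_x\Sigma$, any two of which meet exactly in the same $(m-2)$-plane $V(\Sbf)$. The two-sided excess of \cite{DMS} is
\[
\mathbb E(r,\Sbf):=\int_{\Bbf_1}\dist^2(\cdot,\Sbf)\,d\|T_{x,r}\|+\int_{\Sbf\cap\Bbf_1\setminus\Bbf_{c_0}(V(\Sbf))}\dist^2(\cdot,\spt T_{x,r})\,d\Hcal^m\,,
\]
where $c_0=c_0(m)$. Set $e(r):=\inf_{\mathscr C}\mathbb E(r,\cdot)$. This function is continuous and tends to $0$ with $r$.

By \cite[Theorem 2.5]{DMS} there are $\eps_0,\rho_0\in\,]0,\frac12]$ such that $e(\rho_0r)\leq\frac14\mathbb E(r,\Sbf)$, provided that $\Sbf$ is not a plane and:
\begin{itemize}
\item the mass ratio of $T_{x,r}$ in $\Bbf_1$ is at most $Q+\frac12$;
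\item $\mathbb E(r,\Sbf)$ is at most $\eps_0^2$ times the squared $L^2$ distance of $T_{x,r}$ from the best plane;
\item each point of $V(\Sbf)\cap\Bbf_{1/2}$ is within $\eps_0$ of a point of density at least $Q$;
\item the second fundamental form of $(\Sigma-x)/r$ has squared norm at most $\eps_0^2e(r)$.
\end{itemize}
For small $r$ the first three conditions hold for all almost optimal $\Sbf$, since these converge to $\bigcup\pi_l$. Hence $e(\rho_0r)\leq\frac12e(r)$ whenever $r$ is small and $e(r)\geq Cr^2$.

Choose $\gamma\in\,]0,1[$ with $\rho_0^\gamma\geq\frac12$, a small $s_0$, and $M\geq1$ with $e(s_0)\leq Ms_0^\gamma$. Call $s\leq s_0$ good if $e(s)\leq Ms^\gamma$. If $s$ is good and $\rho_0s$ is not, then $e(s')=Ms'^\gamma$ for some $s'\in[\rho_0s,s]$, and so $\rho_0s'$ is good. Thus every good $s$ is followed by a good radius in $[\rho_0^2s,\rho_0s]$. At a good radius, the lower density bound puts $\spt(T_{x,s})\cap\Bbf_{1/2}$ within $Cs^{\gamma/(m+2)}$ of an almost optimal $\Sbf$. The lemma follows for any $\beta<\gamma/(m+2)$. \qed

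\subsection{Proof of Proposition \ref{p:spine}}
\emph{Step 1: Subdivision.} Up to a null set, the non-flat singular set is a countable union of sets $E$ with the following properties, for some reference planes $\bar\pi_1,\dots,\bar\pi_N$ with spine $\bar L$ and some $\delta>0$ which is small in terms of these planes.
\begin{itemize}
\item At each $x\in E$ the tangent cone has $N$ planes, and $\pi_l$ is $\delta$-close to $\bar\pi_l$.
\item Lemma \ref{l:decay} holds on $E$ with a fixed exponent and below a fixed radius. Each plane of $\Sbf_{x,r}$ is $\delta$-close in direction to some $\bar\pi_l$, and we say that it has \emph{type} $l$.
\item $\overline E$ is a compact subset of a $C^1$ submanifold $S$ of finite $\Hcal^{m-2}$ measure, whose tangent planes are $C\delta$-close to $\bar L$.
\end{itemize}
Fix one such $E$. At its density points $T_xS$ is the spine of the tangent cone.

\smallskip
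\emph{Step 2: A cut-off which selects the planes of type $1$.} Cover the complement of $\overline E$, in a small neighborhood of $\overline E$, by Whitney balls $\Bbf^j=\Bbf_{\ell_j}(p_j)$ with $\ell_j=\dist(p_j,E)/10$, whose doubles have bounded overlap. Let $\{\vartheta_j\}$ be a subordinate partition of unity with $|D\vartheta_j|\leq C/\ell_j$. Choose $x_j\in E$ with $|x_j-p_j|\leq11\ell_j$ and set $\Sbf_j:=\Sbf_{x_j,20\ell_j}$. After decreasing $\beta$, the set $\spt(T)\cap\Bbf^j$ lies within $\ell_j^{1+\beta}$ of $\Sbf_j$.

Let $\varrho_j$ be the distance from the union of the planes of $\Sbf_j$ of type other than $1$. Let $\chi_j$ be $0$ where $\varrho_j\leq\ell_j^{1+\beta}$, be $1$ where $\varrho_j\geq\ell_j^{1+\beta/2}$, and be affine in $\log\varrho_j$ in between. Set $\chi:=\sum\vartheta_j\chi_j$. On $\spt(T)\cap\Bbf^j$, a point with $\chi_j>0$ is within $\ell_j^{1+\beta}$ of a plane of type $1$, and a point with $\chi_j<1$ is within $\ell_j^{1+\beta/2}$ of a plane of another type.

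The $s$-neighborhoods of two affine planes of different types intersect inside the $Cs$-neighborhood of an affine $(m-2)$-plane. By the upper density bound, such a neighborhood has $\mu$-measure at most $Cs^2\ell_j^{m-2}$ in $\Bbf_{2\ell_j}(p_j)$. Summing over dyadic values of $\varrho_j$ we get $\int_{\Bbf^j}|\nabla\chi_j|^2d\mu\leq C\ell_j^{m-2}/|\log\ell_j|$.

For the same reason there is a union $Z_j$ of at most $C$ affine $(m-2)$-planes such that, at a point of $\spt(T)\cap\Bbf^j$ outside
\[
Y_j:=\Bbf^j\cap\Bbf_{C\ell_j^{1+\beta/2}}(Z_j)\,,
\]
the functions $\chi_{j'}$ which enter $\chi$ are all $0$ or all $1$. Hence
\begin{equation}\label{e:chi}
\nabla\chi=0\ \ \mu\text{-a.e.\ on }\Bbf^j\setminus Y_j\,,\qquad\mu(Y_j)\leq C\ell_j^{m+\beta}\,,\qquad\int_{\Bbf^j}|\nabla\chi|^2d\mu\leq\frac{C\ell_j^{m-2}}{|\log\ell_j|}\,.
\end{equation}

\smallskip
\emph{Step 3: A Wiener sum.} Let $\mathcal J$ be the set of $j$ for which $\nabla\chi$ does not vanish $\mu$-a.e.\ on $\Bbf^j$. For $j\in\mathcal J$, some point of $\Bbf^j$ is within $C\ell_j^{1+\beta/2}$ of two planes of different types, which pass through points of $E$ at distance at most $C\ell_j$. This point is then within $C\delta\ell_j$ of $S$. So $\Hcal^{m-2}(S\cap\Bbf_{2\ell_j}(p_j))\geq c\ell_j^{m-2}$, and bounded overlap gives $\sum_{\mathcal J}\ell_j^{m-2}<\infty$. For $x\in E$ set
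\[
\mathcal W(x,r):=\sum_{j\in\mathcal J,\ |p_j-x|\leq r}\frac{\ell_j^{m-2}}{|p_j-x|^{m-2}|\log\ell_j|}+\int_{\Bbf_r(x)}\frac{1-|\nabla d_x|^2}{d_x^m}\,d\mu+r\,.
\]
Since $\int_{\overline E}|p_j-x|^{2-m}d\Hcal^{m-2}(x)\leq C|\log\ell_j|$, the sum is finite for a.e.\ $x$. The integral is finite by the monotonicity formula. Thus $\mathcal W(x,r)\to0$ as $r\downarrow0$, for a.e.\ $x\in E$.

\smallskip
\emph{Step 4: A mean value estimate.} Let $x\in E$, and let $u\in C^2$ satisfy $\sup_{\Bbf_r(x)}|u|+\|\Delta u\|_{x,r}\leq1$ with $r$ small. We claim that for $\rho\leq r/10$
\begin{equation}\label{e:wiener}
\Big|\rho^{-m}\int\chi\,(u-u(x))\,\psi(d_x/\rho)\,d\mu\Big|\leq C(\rho/r)^{3/4}+C\,\mathcal W(x,r)\,.
\end{equation}
Consider a ball $\Bbf^j$ which meets $\Bbf_\rho(x)$, so that $|p_j-x|\leq2\rho$ and $\ell_j\leq\rho$. Apply \eqref{e:cacc} with $\zeta$ the product of a cut-off for $\Bbf^j$ and a logarithmic cut-off between the distances $C\ell_j^{1+\beta/2}$ and $\ell_j^{1+\beta/4}$ from $Z_j$. Covering $\spt\zeta$ by balls of radius $\ell_j^{1+\beta/4}$ shows that $\int\zeta^2|\Delta u|\,d\mu\leq C\ell_j^{m-2+3\beta/16}$. Therefore $\int_{Y_j}|\nabla u|^2d\mu\leq C\ell_j^{m-2}/|\log\ell_j|$, and \eqref{e:chi} gives
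\begin{equation}\label{e:gap}
\int_{\Bbf^j}\big(|\nabla\chi||\nabla u|+\rho^{-1}|\nabla\chi|\big)\,d\mu\leq\frac{C\ell_j^{m-2}}{|\log\ell_j|}\,.
\end{equation}

We use \eqref{e:mean} with $v=\chi\tilde u$, where $\tilde u=u-u(x)$. This is legitimate although $\chi$ is not Lipschitz near $\overline E$, because a cut-off at distance $t$ from $\overline E$ has gradient of $L^1(\mu)$ norm $O(t)$. Writing $\Psi$ for $\Psi(d_x/\rho)$, we have
\[
-\int\nabla v\cdot\nabla\Psi\,d\mu=\int\big(\chi\Psi\Delta u+\Psi\nabla\chi\cdot\nabla u-\tilde u\nabla\chi\cdot\nabla\Psi\big)\,d\mu\,.
\]
Since $u$ is continuous, $M(0^+)=0$. We divide \eqref{e:mean} by $\rho$ and integrate. The term with $\Delta u$ contributes $C(\rho/r)^{3/4}$. By \eqref{e:gap} and $\int_{|p_j-x|/2}^\infty\rho^{1-m}d\rho\leq C|p_j-x|^{2-m}$, the terms with $\nabla\chi$ are bounded by a multiple of the sum in $\mathcal W(x,r)$. The last two terms of \eqref{e:mean} are bounded by a multiple of the rest of $\mathcal W(x,r)$. This proves \eqref{e:wiener}.

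\smallskip
\emph{Step 5: Conclusion.} Repeat Steps 2--4 for each type $l$, and let $\mathcal W$ now be the sum of the resulting functions. Almost every $x_0\in E$ is a density point of each of the sets $\{x\in E:\mathcal W(x,1/p)\leq1/q\}$, $p,q\in\mathbb N$, which contain it. Fix such an $x_0$.

Along a subsequence, $u_i\|T_{x_0,r_i}\|$ converges to a measure with bounded density $Q_lU_l$ on each $\pi_l$. Testing with functions supported away from the other planes, and using varifold convergence, we find $\Delta_{\pi_l}U_l=F$ off $L$. Since $U_l$ is bounded and $L$ has codimension two, the equation holds across $L$ and $U_l\in C^1$.

The rescalings of the cut-off of type $l$ are eventually $1$ near compact subsets of $\pi_l\setminus L$, and $0$ near compact subsets of $\pi_{l'}\setminus L$ for $l'\neq l$. Indeed, a point of $\Bbf^j$ in such a region has distance at least $c\ell_j$ from the planes of $\Sbf_j$ of any type but its own. Given $y\in L\cap\Bbf_{1/4}$, choose $x^i\in E$ with $y_i:=(x^i-x_0)/r_i\to y$ and $\mathcal W(x^i,r_i)\to0$. We may assume that $u_i(y_i)$ converges to a number $u_*$. Then \eqref{e:wiener} gives, for every $l$ and all small $\rho$,
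\[
\Big|\rho^{-m}\int_{\pi_l}(U_l-u_*)\,\psi(|\cdot-y|/\rho)\Big|\leq C\rho^{3/4}\,.
\]
Hence $U_l(y)=u_*$ for every $l$. \qed

\section{Proof of Theorem \ref{t:nonflat}}

If the theorem fails, we can choose $x_0$ as in Proposition \ref{p:spine} and make Assumption \ref{a:main}. For a function $v$ and an $m$-plane $P$, the conformal change formula reads
\begin{equation}\label{e:conformal}
e^{2\phi}\tr_P\nabla^2_{e^{2\phi}g_0}v=\tr_P\nabla^2_{g_0}v+m\langle d\phi,dv\rangle_{g_0}-2\langle d\phi|_P,dv|_P\rangle_{g_0}\,,
\end{equation}
where each trace is taken in the corresponding metric. We apply it to the coordinate functions. Let $\Gamma_0$ be the Christoffel symbols of $g_0$ and let $\Pi^{pq}=\nabla x^p\cdot\nabla x^q$. By \eqref{e:metric},
\[
\Delta x=-\Gamma_0(x)[\Pi]+F\,,\qquad F^\nu=m\,\partial_\nu\phi-2\nabla\phi\cdot\nabla x^\nu+O(\tau a)\,.
\]
Proposition \ref{p:decouple} applies with $z=x$, $W_0=\{0\}$ and $\eta=Ca$, and gives a subspace $W$. Let $Z$ be the orthogonal complement of $W+D^2\phi(0)W+\R D\phi(0)$, which has bounded codimension. For unit $\nu\in Z$ we have $\partial_\nu\phi(0)=0$, and $|D^2\phi(0)(\nu,x)|\leq Ca^2$ on $\spt(T)\cap\Bbf_{r_1}$. Therefore
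\[
\big\|\Delta x^\nu-m\big(\partial_\nu\phi(x)-\partial_\nu\phi(0)-D^2\phi(0)(\nu,x)\big)\big\|_{r_1}\leq C\tau a\,.
\]
The Taylor remainder is at most $Ca|x|^{3/2}$. Moreover $\tau=o(r^{7/2})$ uniformly for $r\geq R^{3\eps}$. So $\|\Delta x^\nu\|_r\leq Car^{7/2}$ for $r\in[R^{3\eps},r_1]$.

If $n\geq n_0$, Corollary \ref{c:scale} provides a unit $\nu\in Z$ and a dyadic $r\in[R^{3\eps},R^{2\eps}]$ such that $u(x):=(\nu\cdot rx)/(ar^{7/2})$ is bounded on $\spt(T_{0,r})\cap\Bbf_{1/2}$, uniformly in $R$. After the dilation by $1/r$ and a shift of the index, $j$ in \eqref{e:phi} ranges over intervals which exhaust $\Z$. Pass to a subsequence along which $\nu$ and all phases converge. The hypotheses of Proposition \ref{p:spine} then hold with right-hand side
\[
F_\infty(x)=-m\sum_{j\in\Z}\sum_{\theta\in\Xi}2^{-3j/2}(\nu\cdot\theta)\big(\sin(2^j\theta\cdot x+\omega_{j,\theta})-\sin\omega_{j,\theta}-2^j(\theta\cdot x)\cos\omega_{j,\theta}\big)\,.
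\]
The partial sums of this series are bounded by $C|x|^{3/2}$.

For $y\in L$, let $V(y,s)$ be the difference between the averages of $U_1$ and $U_2$ on the circles of radius $s$ around $y$ which are orthogonal to $L$. Since $U_1=U_2$ on $L$, we have $|V|\leq Cs$ near the origin. Moreover $\mathcal L_0V$ has the form required in Lemma \ref{l:bessel}, with
\[
f^+_{j,\theta}(s)=\tfrac{im}2\,2^{-3j/2}e^{i\omega_{j,\theta}}(\nu\cdot\theta)\big(J_0(2^jb_1s)-J_0(2^jb_2s)\big)\,,\qquad b_l:=|\pbf_{\pi_l}\theta-\pbf_L\theta|\,.
\]
By \eqref{e:watson}, the integral in Lemma \ref{l:bessel} has modulus
\[
\tfrac m2\,2^{-7j/2}\,|\nu\cdot\theta|\,\big||\pbf_{\pi_1}\theta|^{-2}-|\pbf_{\pi_2}\theta|^{-2}\big|\,.
\]
It decays faster than any power of $2^{-j}$ only if it vanishes. So the nonzero cubic polynomial $(\nu\cdot\theta)(|\pbf_{\pi_1}\theta|^2-|\pbf_{\pi_2}\theta|^2)$ vanishes on $\Xi$, contradicting ($\Xi$1). \qed

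\part{Flat points}

\section{Cylindrical blow-ups}\label{s:cyl}

This section and the next hold for every $C^k$ metric. After a countable subdivision we may restrict to flat points with $\Irm(T,x)>1$ which lie in one $C^1$ submanifold $S$, and whose tangent planes are within $\frac1{10}$ of a fixed plane $\pi_0$. We measure the separation of the sheets by
\[
h(x,r):=\inf_fr^{-m}\int_{\Bbf_r(x)}|\pbf_{\pi_0}^\perp p-f(\pbf_{\pi_0}p)|\,d\mu(p)\,,
\]
where $f:\pi_0\to\pi_0^\perp$ ranges over $1$-Lipschitz maps.

\begin{lemma}\label{l:cyl}
Let $x$ be such a point.
\begin{itemize}
\item[(i)] In Theorem \ref{t:fine}, $h(x,r_i)$ is comparable to $r_i\hbf_i$.
\item[(ii)] If $\lambda_1<\Irm(T,x)<\lambda_2$, there is $C$ such that $C^{-1}t^{\lambda_2}\leq h(x,tr)/h(x,r)\leq Ct^{\lambda_1}$ for all $t\leq1$ and all small $r$.
\item[(iii)] For a.e.\ $x$, every fine blow-up at $x$ is invariant along $L:=T_xS\subset\pi$.
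\end{itemize}
\end{lemma}

\begin{proof}
In the setting of Theorem \ref{t:fine}, let $(x_i-x)/r_i\to y\in\pi$ and $B_t(y)\subset B_2$. We claim that for large $i$
\begin{equation}\label{e:compare}
C^{-1}t^{-m}\int_{B_t(y)}|\varphi|\leq\frac{h(x_i,tr_i)}{r_i\hbf_i}\leq Ct^{-m}\int_{B_t(y)}|\varphi|\,,
\end{equation}
with $C$ independent of $t$, $y$ and $\varphi$. For the upper bound, take for $f$ the map whose graph is $\Mcal_i$. For the lower bound, note that two points $p,p'$ in the same normal fiber of $\Mcal_i$ satisfy $|\pbf_{\pi_0}(p-p')|\leq\frac15|p-p'|$. For any admissible $f$, the integrand is therefore at least $\frac14|p-p'|$ at one of them. Since $\varphi$ has average zero, $|\varphi|$ is controlled by the diameter of its set of values, and \eqref{e:compare} follows.

Taking $x_i=x$ gives (i). It also shows that, for each fixed $t$, the ratio $h(x,tr)/h(x,r)$ lies between $C^{-1}t^{\Irm(T,x)}$ and $Ct^{\Irm(T,x)}$ for small $r$. We iterate this with one small $t$, and use the monotonicity of $r^mh(x,r)$ for intermediate radii, to get (ii).

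For $p\in\mathbb N$ and rational $\lambda_1$, consider the set of points at which the upper bound of (ii) holds with $C=p$ for all $r\leq1/p$. Almost every $x$ is a density point of each of these sets which contains it. For such an $x$ we have $L\subset\pi$, and \eqref{e:compare} gives $t^{-m}\int_{B_t(y)}|\varphi|=O(t^{\lambda_1})$ for all $y\in L\cap B_1$ and all $\lambda_1<\Irm(T,x)$. So the frequency of $\varphi$ at $y$ is at least its degree of homogeneity. By the monotonicity of the frequency \cite[Theorem 3.15]{DS1}, $\varphi$ is also homogeneous about $y$, and hence invariant in the direction $y$.
\end{proof}

At a point as in (iii) we use coordinates $(y,z)\in L\times\mathbb C$ on $\pi$, with $z=se^{i\vartheta}$. By the classification of planar homogeneous Dir-minimizers \cite[Proposition 5.1]{DS1}, we have $\lambda:=\Irm(T,x)=p/q$ with $p,q$ coprime and $q\leq Q$, and
\begin{equation}\label{e:class}
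\varphi(y,z)=k_0\llbracket0\rrbracket+\sum_{l\geq1}k_l\sum_{\zeta^q=z}\llbracket A_l\zeta^p\rrbracket\,.
\end{equation}
Here the $A_l$ are injective real-linear maps, and the different summands have disjoint supports for $z\neq0$. In particular $\lambda\geq1+1/Q$.

\section{A H\"older estimate at tame points}\label{s:holder}

This is the only section in which tameness is used. Fix $\sigma:=1/\sqrt2$, an irrational number between $\frac12$ and $\frac34$.

\begin{proposition}\label{p:holder}
For a.e.\ tame point $x$ there are $C$ and $r_0>0$ such that, for every $C^2$ function $u$ and all $s\leq r\leq r_0$,
\[
\inf_{c\in\R}|u-c|_{x,s}\leq C(s/r)^\sigma\big(|u|_{x,r}+\|\Delta u\|_{x,r}\big)\,.
\]
\end{proposition}

We first describe the limits of functions on the currents $T_i:=T_{x,r_i}$. Let $x$ be a tame density point of $\Sing(T)\cap S$ which satisfies Lemma \ref{l:cyl}(iii), and pass to a subsequence as in Theorem \ref{t:fine}. We define a finite covering $\Ccal\to\pi\setminus L$, with a locally constant integer weight, and a continuous function $\hat\varphi$ on $\Ccal$ whose values on each fiber are those of $\varphi$. For each sheet of $\Ccal$ over a small disk $B\Subset B_2\setminus L$, we also define cut-offs $\chi_i$ on the part of $\spt(T_i)$ above $B$.

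In case (a) of Definition \ref{d:tame}, $\Ccal$ is the graph of $\varphi$ over $\pi\setminus L$, with weight one. We set $\chi_i:=\chi(\nbf_i/\hbf_i)$, where $\chi$ is a smooth cut-off which is $1$ near the values of the chosen sheet on $\overline B$ and $0$ near those of the other sheets.

In case (b), the plane in Definition \ref{d:tame} is $L$, because singular points accumulate at every point of $L$. Above $B$ the set $\spt(T_i)$ is a disjoint union of smooth graphs, and these converge to $B$ in $C^1$ by Allard's theorem. Along a subsequence, their multiplicities and their monodromy around $L$ do not depend on $i$. They define $\Ccal$, and $\chi_i$ is the indicator function of one graph. On it $\nbf_i/\hbf_i$ is bounded in $W^{1,2}$, and so subconverges to one branch of $\varphi$. This defines $\hat\varphi$.

In both cases
\begin{equation}\label{e:sheet}
\int|\nabla\chi_i|^2\,d\|T_i\|\to0\,.
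\end{equation}
In case (a) this follows from Theorem \ref{t:fine}. On the graph of $N_i$, the integrand is supported in a set of vanishing measure and is bounded by the equi-integrable functions $C|DN_i|^2/\hbf_i^2$. On the rest of $T_i$, which has mass $o(\hbf_i^2)$, it is bounded by $C/\hbf_i^2$.

Identify $\Mcal_i$ with $\pi$ by projection. For $\xi\in B$ outside a set of vanishing measure, the slice of $T_i$ by $\pbf_i$ at $\xi$ has exactly one point $p_i(\xi)$ with $\chi_i\neq0$. There $\chi_i=1$, and the multiplicity equals the weight. We say that $u_i\to U$, for a function $U$ on $\Ccal$, if $u_i\circ p_i\to U$ in measure for all disks and sheets. For instance, $\nbf_i/\hbf_i\to\hat\varphi$.

\begin{lemma}\label{l:compact}
Let $u_i$ be $C^2$ functions which are bounded in $L^\infty\cap W^{1,2}(\|T_i\|)$ on a ball. Then a subsequence converges to a function $U$ on the corresponding part of $\Ccal$, and the integrals of $u_i$ and $u_i^2$ on smaller balls converge to the weighted integrals of $U$ and $U^2$. If moreover $\Delta u_i-F_i\to0$ in $L^1$, where the $F_i$ are uniformly bounded and $F_i\to F$, then $\Delta U=F$ on $\Ccal$.
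\end{lemma}

\begin{proof}
The push-forward under $\pbf_i$ of $T_i$ weighted by $\chi_iu_i$ is a function whose variation is at most $C\int|\nabla(\chi_iu_i)|\,d\|T_i\|\leq C$. It equals the weight times $u_i\circ p_i$ outside a set of vanishing measure. Compactness in $BV$ gives $U$. The integrals converge because the tilt of $T_i$ tends to zero and thin neighborhoods of $L$ have small mass. For $\zeta\in C_c^\infty(B)$, extended constantly along $\pi^\perp$, \eqref{e:sheet} gives
\[
\int\chi_i(\zeta\Delta u_i-u_i\Delta\zeta)\,d\|T_i\|=\int\nabla\chi_i\cdot(u_i\nabla\zeta-\zeta\nabla u_i)\,d\|T_i\|\to0\,.
\]
In the limit this is the equation for $U$.
\end{proof}

\subsection{Proof of Proposition \ref{p:holder}}
Let $\mathrm{osc}(s):=\inf_c|u-c|_{x,s}$. We claim that there are $\delta,r_0>0$ such that for $s\leq r_0$
\begin{equation}\label{e:three}
\mathrm{osc}(s)\leq2^\sigma\mathrm{osc}(\tfrac s2)\ \text{ and }\ \|\Delta u\|_{x,s}\leq\delta\,\mathrm{osc}(\tfrac s2)\quad\Longrightarrow\quad\mathrm{osc}(\tfrac s2)\leq2^\sigma\mathrm{osc}(\tfrac s4)\,.
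\end{equation}
Otherwise we rescale and normalize a sequence of counterexamples. By Lemma \ref{l:basic}(i), \eqref{e:cacc} and Lemma \ref{l:compact}, we obtain a harmonic function $U$ on the part of some $\Ccal$ above $B_1$, bounded above each smaller disk, with
\[
\mathrm{osc}_U(1)\leq2^\sigma\,,\qquad\mathrm{osc}_U(\tfrac12)=1\,,\qquad\mathrm{osc}_U(\tfrac14)\leq2^{-\sigma}\,.
\]
Each component of $\Ccal$ is the product of $L$ and a two-dimensional cone whose angle is an integer multiple of $2\pi$. By separation of variables, $U$ is an orthogonal sum of homogeneous harmonic functions of nonnegative rational degrees $\gamma$. Hence $\mathrm{osc}_U(s)^2=\sum c_\gamma s^{2\gamma}$ with $c_\gamma\geq0$. The Cauchy--Schwarz inequality gives $1\leq\mathrm{osc}_U(1)\,\mathrm{osc}_U(\frac14)\leq1$. Equality forces a single degree, equal to $\sigma$. As $\sigma$ is irrational, this proves \eqref{e:three}.

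Since $\sigma<\frac34$, if the hypotheses of \eqref{e:three} hold at $s$ then they hold at $s/2$, and so at all smaller dyadic multiples of $s$. Because $u$ is Lipschitz and $\sigma<1$, this is possible only if $\mathrm{osc}(s/2)=0$. Thus for every $s\leq r_0$
\[
\mathrm{osc}(s/2)\leq\max\{2^{-\sigma}\mathrm{osc}(s),\ \delta^{-1}\|\Delta u\|_{x,s}\}\,.
\]
Iteration gives the proposition. \qed

\section{A minimal center}\label{s:center}

We now make Assumption \ref{a:main} at a flat point $x_0$ which satisfies Lemma \ref{l:cyl}(iii) and has $\lambda=\Irm(T,x_0)\leq\Lambda$. We write $x=(x',x'')\in\pi\times\pi^\perp$ and $\Cbf_r:=\{|x'|<r\}\cap\Bbf_2$. Since $\lambda\geq1+1/\Lambda$, Theorem \ref{t:known}(ii) bounds the tilt excess by $CR^{1/\Lambda}$. Near a point of density $Q$, the height is bounded by a multiple of the excess to the power $\frac1{2m}$, see \cite[Theorem A.1]{DS2}. Thus
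\begin{equation}\label{e:flat}
|x''|\leq C\tau\ \text{ on }\spt(T)\cap\Bbf_2\,,\qquad\int_{\Bbf_2}|\vec T-\vec\pi|\,d\mu\leq C\tau\,.
\end{equation}
In particular, on $B_1$ the projection of $\mu$ differs from $Q\,dx'$ by a measure of mass at most $C\tau$.

Let $h(r):=h(x_0,Rr)/R$, computed before the dilation, and let $h:=h(1)$. By Lemma \ref{l:cyl}(ii), $h(\cdot)$ is doubling and, for $r\leq1$,
\begin{equation}\label{e:h}
R^\Lambda\leq h\leq C\tau\,,\qquad C^{-1}r^{\Lambda+1}h\leq h(r)\leq Ch\,.
\end{equation}
Writing the surfaces $\Mcal_i$ as graphs in the chart, Theorem \ref{t:fine} and Lemma \ref{l:cyl}(i) give for each $r\in[R^{3\eps},1]$ a Lipschitz map $f_r$ with
\begin{equation}\label{e:fr}
\int_{\Cbf_r}|x''-f_r(x')|\,d\mu\leq Cr^mh(r)\,.
\end{equation}
We need one exactly minimal graph which has this accuracy on the whole range of scales.

\begin{proposition}\label{p:center}
There are $\rho>0$, independent of $R$, and maps $f_0,f:B_{4\rho}\to\pi^\perp$ whose graphs are minimal for $g_0$ and for $e^{2\phi}g_0$ respectively, with $\|f_0\|_{C^{2,1/2}}\leq C\tau$ and $\|f-f_0\|_{C^{2,1/2}}\leq Ca$. The function $w:=x''-f(x')$ satisfies
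\begin{gather}
|\Delta w|\leq C\tau(|w|+|\nabla w|)+Ca\,,\label{e:w1}\\
\sup_{\Bbf_r}|w|\leq Ch(r)\qquad\text{for all }r\in[R^{3\eps},2\rho]\,.\label{e:w2}
\end{gather}
\end{proposition}

The next lemma shows that the perturbation enters the equation for $w$ only through terms proportional to $w$ and $\nabla w$.

\begin{lemma}\label{l:source}
The map $z=(x',w)$ satisfies the hypotheses of Proposition \ref{p:decouple} with $W_0=\pi$ and $\eta=Cah$. For unit $\nu\perp\pi$,
\[
F^\nu=m\,D^2\phi(x',0)(\nu,w)-2\nabla\phi\cdot\nabla w^\nu+F_1^\nu\,,\qquad\|F_1^\nu\|_\rho\leq C\tau^{1/4}ah\,.
\]
\end{lemma}

Both proofs use the following notation. Given a map $f$ with $\|f\|_{C^2}\leq C\tau$, let $w=x''-f(x')$, $z=(x',w)$ and $\bar z=(x',0)$. For an $m$-plane $P$ at $x$, let $\hat P:=Dz(P)$ and
\[
\Acal_f(z,\hat P):=\tr_P\nabla^2_{g_0}w=-D^2f(x'):\Pi_0'-Dw\,\Gamma_0(x)[\Pi_0]\,.
\]
Here $\Pi_0=\sum e_i\otimes e_i$ for a $g_0$-orthonormal basis of $P$, and $\Pi_0'$ is its horizontal block. When $P$ is the tangent plane of $T$, the distance of $\hat P$ from $\pi$ is comparable to $|\nabla w|$. The graph of $f$ is $g_0$-minimal if and only if $\Acal_f(\bar z,\pi)=0$.

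\subsection{Proof of Proposition \ref{p:center}}
On a fixed disk, the minimal surface system for $g_0$ has the form $\Delta_\pi f+\mathcal N(f)=0$. The map $\mathcal N:C^{2,1/2}\to C^{0,1/2}$ has size and Lipschitz constant $O(\tau)$ on balls of radius $O(\tau)$. So the Dirichlet problem with data of size $O(\tau)$ is solved by contraction. For any such solution \eqref{e:w1} holds, since $\Acal_f$ is $C\tau$-Lipschitz in $(w,\hat P)$ and $\|g-g_0\|_{C^1}\leq Ca$.

\smallskip
\emph{Step 1: Improvement.} Let $f$ be such a solution on $B_\varrho$, with $\varrho$ independent of $R$, and suppose that $\sup_{\Cbf_\varrho}|w|\leq H$ where $h\leq H\leq C\tau$. We claim that there is a solution $\tilde f$ on $B_{\varrho/8}$ for which $\tilde w=x''-\tilde f(x')$ satisfies
\begin{equation}\label{e:improve}
\sup_{\Cbf_{r/2}}|\tilde w|\leq Ch(r)+Cr^{-m}\tau^{1/3}H\qquad\text{for all }r\in[R^{3\eps},\varrho/8]\,.
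\end{equation}
For a function $v$, define its average $\overline v$ over the fibers by $Q\int\zeta\,\overline v\,dx'=T(\zeta v\,dx')$ for all $\zeta=\zeta(x')$. Since $a\leq\tau H$, Lemma \ref{l:basic}(iii) gives $\int_{\Cbf_{\varrho/2}}|\nabla w|^2d\mu\leq CH^2$. As $\partial T=0$, the function $\overline w$ has $BV$ norm at most $CH$ on $B_{\varrho/2}$. For $\zeta\in C_c^2(B_{\varrho/2})$, \eqref{e:flat} and \eqref{e:w1} give
\[
Q\Big|\int\overline w\,\Delta_\pi\zeta\,dx'\Big|\leq\Big|\int\zeta\,\Delta w\,d\mu\Big|+C\tau H\|\zeta\|_{C^2}\leq C\tau H\|\zeta\|_{C^2}\,.
\]
The mollification of $\overline w$ at scale $\tau^{1/3}$ is therefore within $C\tau^{1/3}H$ of $\overline w$ in $L^1$, and its Laplacian has $L^1$ norm at most $C\tau^{1/3}H$. Subtracting a Newtonian potential, we find a harmonic map $e$ on $B_{\varrho/4}$ with $\|\overline w-e\|_{L^1}\leq C\tau^{1/3}H$. In particular $\|e\|_{C^3(B_{\varrho/8})}\leq CH$.

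Let $\tilde f$ be the solution on $B_{\varrho/8}$ with boundary values $f+e$. Then $|\tilde f-f-e|\leq C\tau H$. So $|\tilde w|\leq CH$, and the fiber average of $\tilde w$ has $L^1$ norm at most $C\tau^{1/3}H$. Now $f_r-\tilde f$ is the fiber average of $\tilde w-(x''-f_r)$, and so \eqref{e:fr} gives
\[
\int_{B_r}|f_r-\tilde f|\,dx'\leq Cr^mh(r)+C\tau^{1/3}H\,.
\]
We integrate the inequality $|\tilde w|\leq|x''-f_r|+\min\{|f_r-\tilde f|,CH\}$ over $\Cbf_r$, and use the remark after \eqref{e:flat}. This gives the same bound for $\int_{\Cbf_r}|\tilde w|\,d\mu$, and Lemma \ref{l:basic}(iii) yields \eqref{e:improve}.

\smallskip
\emph{Step 2: Iteration.} Start from the solution on $B_1$ with zero boundary values, for which $H=C\tau$. Each application of Step 1 replaces $H$ by $C(h+\tau^{1/3}H)$ and divides the radius by $16$. Since $h\geq R^\Lambda$, we reach $H=Ch$ after a number of steps which is independent of $R$. Let $f_0$ be the result of one more step. By \eqref{e:h} and the choice of $\eps$, we have $r^{-m}\tau^{1/3}h\leq Ch(r)$ for $r\geq R^{3\eps}$. Hence \eqref{e:improve} gives \eqref{e:w2} for $f_0$.

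Finally, let $f$ solve the minimal surface system for $e^{2\phi}g_0$ with the boundary values of $f_0$. By \eqref{e:conformal} and \eqref{e:metric}, the same contraction gives $\|f-f_0\|_{C^{2,1/2}}\leq Ca$. Since $a\leq Ch(r)$ in our range, \eqref{e:w1} and \eqref{e:w2} hold for $f$. \qed

\subsection{Proof of Lemma \ref{l:source}}
Let $\mathcal B(z):=\langle d\phi,dw\rangle_{g_0}$ and $\mathcal E:=\Acal_f-\Acal_{f_0}$. By \eqref{e:conformal}, the minimality of the two graphs gives $\Acal_{f_0}(\bar z,\pi)=0$ and $\mathcal E(\bar z,\pi)+m\mathcal B(\bar z)=0$. Therefore, up to an error $O(R^D)$ for every $D$,
\begin{equation}\label{e:split}
e^{2\phi}\big(\Delta w+2\nabla\phi\cdot\nabla w\big)=\Acal_{f_0}(z,\hat P)+\big[\mathcal E(z,\hat P)-\mathcal E(\bar z,\pi)\big]+m\big[\mathcal B(z)-\mathcal B(\bar z)\big]\,.
\end{equation}

Let $\hat g_0$ be the metric $g_0$ in the coordinates $(x',x''-f_0(x'))$, and let $\hat\Gamma$ be its Christoffel symbols. The first term on the right is the vertical part of $-\hat\Gamma(z)[\Pi]$, where $\Pi=\sum e_i\otimes e_i$ for a $\hat g_0(z)$-orthonormal basis of $\hat P$. Interior estimates for $f_0$ give condition (a) of Proposition \ref{p:decouple}, and condition (b) is clear.

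For the second term, write $\Acal_f=D^2f:a_1+a_2$, where $a_1$ and $a_2$ are smooth functions of $(z,\hat P,f,Df)$. Their derivatives up to order two are $O(1)$ for $a_1$ and $O(\tau)$ for $a_2$. Moreover $\partial_za_1=O(\tau)$. Also $\partial_{\hat P}a_1=O(\tau)$ at $\hat P=\pi$, because the horizontal block of the Euclidean projection onto a plane is stationary at $\pi$. Since $\|f-f_0\|_{C^2}\leq Ca$ and $|D^2f_0|\leq C\tau$, we obtain
\[
|\mathcal E(z,\hat P)-\mathcal E(\bar z,\pi)|\leq Ca\big(\tau|w|+\tau|\nabla w|+|\nabla w|^2\big)\,.
\]

For the third term, \eqref{e:metric} and $|x''|+|f|+|Df|\leq C\tau$ give
\[
\nu\cdot(\mathcal B(z)-\mathcal B(\bar z))=D^2\phi(x',0)(\nu,w)+O(a\tau^{1/2}|w|)\,.
\]
Removing the factor $e^{2\phi}$ from \eqref{e:split} costs $O(a\tau(|w|+|\nabla w|))$. So the formula of the lemma holds with
\[
|F_1^\nu|\leq Ca\big(\tau^{1/2}|w|+\tau|\nabla w|+|\nabla w|^2\big)+R^A\,.
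\]
By \eqref{e:w1}, \eqref{e:w2} and Lemma \ref{l:basic}(iii), on all balls of radius $s$ we have
\[
s^{2-m}\int_{\Bbf_s(y)\cap\Bbf_\rho}|\nabla w|^2d\mu\leq C\min\{s^2,h^2\}\,.
\]
Hence $\|w\|_\rho+\|\nabla w\|_\rho\leq Ch$ and $\||\nabla w|^2\|_\rho\leq Ch^{5/4}\leq C\tau^{1/4}h$. This proves the bound on $F_1^\nu$, and also $\|F^\nu\|_\rho\leq Cah$. \qed

\section{Proof of Theorem \ref{t:flat}}

Suppose that the theorem fails. Then there is a set $E\subset S$ of positive outer measure which consists of tame points of density and degree at most $\Lambda$, and on which Proposition \ref{p:holder} holds with fixed $C$ and $r_0$. Choose a density point $x_0$ of $E$ which satisfies Lemma \ref{l:cyl}(iii), and make Assumption \ref{a:main}.

\smallskip
\emph{Step 1: Choice of a direction and a scale.} Apply Proposition \ref{p:decouple} as allowed by Lemma \ref{l:source}, and let $Z$ be the orthogonal complement of $W+D^2\phi(0)W$. It has bounded codimension. For unit $\nu\in Z$, both $\nabla\phi\cdot\nabla w^\nu$ and $D^2\phi(0)(\nu,w)$ have norm $\|\cdot\|_{r_1}$ at most $Ca^2h$. Therefore
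\begin{equation}\label{e:final}
\big\|\Delta w^\nu-m\big(D^2\phi(x',0)-D^2\phi(0)\big)(\nu,w)\big\|_{r_1}\leq C\tau^{1/4}ah\,.
\end{equation}
Let $b(r):=ar^{5/2}h(r)$. By \eqref{e:h} and the choice of $\eps$, we have $b(r)\geq R^A$ and $\tau^{1/4}ah=o(b(r))$ uniformly for $r\in[R^{3\eps},r_1]$. With \eqref{e:w2} we get $\|\Delta w^\nu\|_r\leq Cb(r)$. If $n\geq n_0$, Corollary \ref{c:scale} provides a unit $\nu\in Z$ and a dyadic $r\in[R^{3\eps},R^{2\eps}]$ such that $u(x):=w^\nu(rx)/b(r)$ is bounded on $\spt(T_{0,r})\cap\Bbf_{1/2}$, uniformly in $R$.

\smallskip
\emph{Step 2: The limit.} The currents $T_{0,r}$ are rescalings of the original current at $x_0$. Pass to a subsequence for which $\varphi$ and $\Ccal$ are defined, and $\nu$ and all phases converge. By \eqref{e:w2} and Lemmas \ref{l:basic} and \ref{l:compact}, we may assume that $u\to U$ and that $w(r\,\cdot)/h(r)$ converges on $\Ccal$.

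The differential of $w$ tends uniformly to $\pbf_\pi^\perp$. So the difference between the values of $w$ at two points of one normal fiber is, to leading order, the difference between the values of the normal section. By Lemma \ref{l:cyl}(i), the limit of $w(r\,\cdot)/h(r)$ is therefore $c_*\hat\varphi+e$, where $c_*>0$ and $e$ is a bounded single-valued function on $\pi$. By \eqref{e:final} and Lemma \ref{l:compact}, above $B_{1/4}$ we have
\begin{equation}\label{e:limit}
\Delta U=-m\sum_{j\in\Z}\sum_{\theta\in\Xi}2^{-j/2}(\nu\cdot\theta)\,\big(\theta\cdot(c_*\hat\varphi+e)\big)\big(\cos(2^j\theta\cdot x'+\omega_{j,\theta})-\cos\omega_{j,\theta}\big)\,.
\end{equation}
Every point of $L$ is a limit of rescaled points of $E$. Proposition \ref{p:holder} thus passes to the limit at each $y\in L\cap B_{1/8}$. By interior estimates for \eqref{e:limit}, the oscillation of $U$ on the part of $\Ccal$ above the circle $\{y\}\times\{|z|=s\}$ is at most $Cs^\sigma$.

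\smallskip
\emph{Step 3: The slow mode.} Let $\kappa\in\,]-\frac12,\frac12]$ be such that $\lambda-\kappa\in\Z$.

If $\kappa\neq0$, choose a component of $\Ccal$ on which $\hat\varphi\neq0$, and let $\varphi_*$ be the restriction of $\hat\varphi$ to it. Let $V(y,s)$ be the angular average of $Ue^{-i\kappa\vartheta}$ on this component. It is well defined, because by \eqref{e:class} the number of sheets of the component is a multiple of $q$.

If $\kappa=0$, choose two components on which $\hat\varphi$ is given by different branches of $\varphi$, and let $\varphi_*$ be the difference of these branches. They exist because $\varphi$ is nonzero and has average zero. Let $V$ be the difference between the angular averages of $U$ on the two components.

In both cases the operation $U\mapsto V$ annihilates functions which are single-valued on $\pi$. Hence $|V|\leq Cs^\sigma$, and $e$ does not contribute to $\mathcal L_\kappa V$. So Lemma \ref{l:bessel} applies. By \eqref{e:class},
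\[
\theta\cdot\varphi_*=s^\lambda\big(c(\theta)e^{i\lambda\vartheta}+\overline{c(\theta)}e^{-i\lambda\vartheta}\big)
\]
for a nonzero real-linear map $c:\R^n\to\mathbb C$. Write $b_0:=|\pbf_L\theta|$ and $\pbf_\pi\theta-\pbf_L\theta=b_1e^{i\vartheta_0}$, so that $0<b_1<b_0$ by ($\Xi$2) and ($\Xi$3). The angular average of $e^{ip\vartheta+it\cos(\vartheta-\vartheta_0)}$ is $i^{|p|}e^{ip\vartheta_0}J_{|p|}(t)$ if $p\in\Z$, and zero otherwise. Therefore $f^+_{j,\theta}(s)$ equals $-\frac m2c_*2^{-j/2}e^{i\omega_{j,\theta}}(\nu\cdot\theta)s^\lambda$ times
\[
c(\theta)\,i^{\lambda-\kappa}e^{i(\lambda-\kappa)\vartheta_0}J_{\lambda-\kappa}(2^jb_1s)+\overline{c(\theta)}\,i^{\lambda+\kappa}e^{-i(\lambda+\kappa)\vartheta_0}J_{\lambda+\kappa}(2^jb_1s)\,,
\]
where the second term is present only if $\kappa\in\{0,\frac12\}$. We apply \eqref{e:watson}, with $\kappa$ for the first term and $-\kappa$ for the second. The integral in Lemma \ref{l:bessel} then has modulus $2^{-j(\lambda+5/2)}|\nu\cdot\theta|\,|X(\theta)|$, up to a positive factor independent of $j$, where
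\[
X(\theta):=c(\theta)\,i^{\lambda-\kappa}e^{i(\lambda-\kappa)\vartheta_0}\Big(\frac{b_0}{b_1}\Big)^\kappa+\overline{c(\theta)}\,i^{\lambda+\kappa}e^{-i(\lambda+\kappa)\vartheta_0}\Big(\frac{b_1}{b_0}\Big)^\kappa\,,
\]
with the same convention on the second term. We conclude that $(\nu\cdot\theta)X(\theta)=0$ for every $\theta\in\Xi$.

\smallskip
\emph{Step 4: Contradiction.} If $\kappa\neq0$, then $X(\theta)=0$ only when $c(\theta)=0$. For $\kappa=\frac12$ this is because $b_1\neq b_0$. So the nonzero quadratic polynomial $(\nu\cdot\theta)c(\theta)$ vanishes on $\Xi$.

If $\kappa=0$, then $X(\theta)$ is a nonzero multiple of $\theta\cdot\varphi_*(\pbf_\pi\theta)$, and $\varphi_*:\pi\to\pi^\perp$ is a nonzero homogeneous polynomial of degree $\lambda\leq\Lambda$. So the nonzero polynomial $(\nu\cdot\theta)(\theta\cdot\varphi_*(\pbf_\pi\theta))$, of degree at most $\Lambda+2$, vanishes on $\Xi$.

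Both conclusions contradict ($\Xi$1). This proves Theorem \ref{t:flat}, and with it Theorem \ref{t:main}. \qed

\end{document}
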